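\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Ssupp}{SS}
\newcommand{\hG}{{\widehat G}}
\newcommand{\hM}{{\widehat M}}
\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bV}{\mathbb V}
\newcommand{\Ql}{\overline{\mathbb Q}_l}
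\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sH}{\mathsf H}
\newcommand{\pH}{{}^{p}\!H}

\title{$\hG$-local systems with torsion coefficients are automorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a split semisimple group $G$ over a global function field $K$ whose characteristic $p$ does not divide the order of the Weyl group. We prove that every continuous representation of the Galois group of $K$ in $\hG(\Lambda)$, where $\Lambda$ is a finite coefficient ring of residue characteristic $l\neq p$, comes from a $\Lambda$-valued Hecke eigenform on $G(\bA_K)$ with Whittaker coefficient $1$. The field $K$ is not extended, and nothing is assumed about $l$, the image, or the ramification. It follows that the Frobenius traces of any such representation are interpolated by finitely many automorphic representations in characteristic zero.
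\end{abstract}

\tableofcontents

\section{Introduction}

Fix a global function field $K$, with field of constants $\bF_q$ of characteristic $p$, and write $X$ for its curve. Fix also a split semisimple group $G$ over $\bF_q$, with Weyl group $W$ and dual group $\hG$, and a prime $l\ne p$. V.~Lafforgue \cite{VL} attached $\hG(\Ql)$-valued Galois representations to cusp forms on $G$. In the other direction, B\"ockle, Harris, Khare and Thorne \cite[Theorem 1.1]{BHKT} proved that a representation $\pi_1(X)\to\hG(\Ql)$ with Zariski dense image becomes automorphic over a finite extension of $K$.

Geometric methods have since removed the extension, under hypotheses on $p$. Building on \cite{AG+}, Gaitsgory and Raskin \cite{GR} proved the unramified geometric Langlands equivalence with $\Ql$-coefficients over a union of components of the stack of local systems, and the preprint \cite{OA1} shows that no component is missing. Eigensheaves for dense parameters with regular unipotent monodromy at one point are constructed in \cite{OA2}, and for $\mathrm{SL}_n$ they are given Weil structures, after a constant extension, in \cite{OA3}.

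Here we allow arbitrary torsion coefficients, and drop all conditions on the representation. Let $\cO$ be the ring of integers of a finite extension of $\mathbb Q_l$ containing $q^{1/2}$ and the $p$-th roots of unity. Let $N$ be the unipotent radical of a Borel subgroup of $G$. A non-zero rational differential $\eta$ on $X$ determines a generic character $\psi_N$ of $N(K)\backslash N(\bA_K)$. Let $S$ be a non-empty finite set of places containing the zeros and poles of $\eta$, and let $\Gamma_{K,S}=\pi_1(X-S)$. For $v\notin S$ and a representation $V$ of $\hG$ with character $\chi_V$, let $T_{V,v}$ be the corresponding Hecke operator.

\begin{theorem}\label{main}
Suppose that $p\nmid\#W$. Let $\Lambda$ be an $\cO$-algebra of finite cardinality, and let $\sigma:\Gamma_{K,S}\to\hG(\Lambda)$ be any continuous homomorphism. Then there is a function $f:G(K)\backslash G(\bA_K)\to\Lambda$, invariant under an open compact subgroup containing $\prod_{v\notin S}G(\cO_{K_v})$, such that:
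\begin{enumerate}
\item $T_{V,v}f=\chi_V(\sigma(\Frob_v))f$ for all $V$ and all $v\notin S$.
\item $\cW(f):=\int_{N(K)\backslash N(\bA_K)}f(n)\psi_N(n)\,dn=1$.
\end{enumerate}
\end{theorem}

Write $\cH$ for the abstract spherical Hecke algebra over $\cO$ away from $S$, and $e_\sigma$ for its character $T_{V,v}\mapsto\chi_V(\sigma(\Frob_v))$. The next statement is a form of `$R=\mathbb T$' for Frobenius traces, valid at every residual representation.

\begin{corollary}\label{interp}
In the situation of Theorem \ref{main}, there are finitely many representations $\tau_1,\dots,\tau_m:\Gamma_{K,S}\to\hG(\Ql)$, each attached to a cuspidal automorphic representation of a Levi subgroup of $G$, such that $e_\sigma$ factors through the image of $(e_{\tau_1},\dots,e_{\tau_m}):\cH\to\Ql^{\,m}$. This image is a reduced finite flat $\cO$-algebra.
\end{corollary}

For comparison with \cite{BHKT}, we also record what the theorem gives in characteristic zero.

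\begin{corollary}\label{charzero}
Suppose that $p\nmid\#W$, and let $\sigma:\Gamma_{K,S}\to\hG(\Ql)$ be continuous, with image in no proper parabolic subgroup. Then there is a $\Ql$-valued cusp form on $G(\bA_K)$ with properties (i) and (ii) above.
\end{corollary}

The main point of Theorem \ref{main} is that $\sigma$ may be residually reducible, even residually trivial, and that $l$ may be small. Under suitable irreducibility hypotheses the deformation ring is reduced and finite flat \cite[Theorem 5.14]{BHKT}, so torsion eigensystems are controlled by those of characteristic zero. No such description is available in general. In particular, Corollary \ref{interp} has a purely Galois-theoretic consequence: a polynomial relation among Frobenius traces which holds for all representations of $\Gamma_{K,S}$ in characteristic zero holds for all torsion representations too. (With $\Ql$-coefficients, the ring of functions on the stack of such representations is studied in \cite{GLR}.)

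We expect the theorem to hold for every $p$, but have not proved this. The hypothesis $p\nmid\#W$, which is absent from \cite{BHKT}, is needed to quote \cite{GR,OA1} and again in \S\ref{micro}. We do not bound the level of $f$ at $S$, and we treat Hecke operators only, not general excursion operators.

The proof has four ingredients.
\begin{enumerate}
\item \emph{Traces do not see isogenies.} Let $R$ be a power series ring over $\cO$ with an automorphism $\gamma$. A $\gamma$-semilinear operator on a finite $R$-module has a trace in the ring of coinvariants of $\gamma$. That ring may have much torsion, yet the trace depends only on the module with $l$ inverted (Lemma \ref{trace}). This is what lets us obtain a torsion result from the geometric Langlands equivalence over $\Ql$.
\item \emph{Degeneration.} We realize $(X-S,\sigma)$ as an open part of a limit of smooth projective curves $Y$ carrying unramified local systems with monodromy group all of $\hG(\Lambda)$. Nodal degenerations are used to create tame level structure in \cite{NY,OA2}. To reach wild ramification we allow arbitrary Gorenstein singularities, and use Godeaux--Serre varieties \cite{Se}.
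\item \emph{A family of eigensheaves.} Over a smooth deformation ring $R$ of the local system on $Y$, we construct a Hecke eigensheaf up to isogeny. The tool is the averaging functor of Frenkel, Gaitsgory and Vilonen \cite{FGV}.
\item \emph{Nearby cycles preserve the Whittaker coefficient.} In characteristic zero the Whittaker functional is a microstalk \cite{FR,NT}, and this also holds in smooth families \cite{FK}. We prove a substitute in characteristic $p$ which is valid for singular curves.
\end{enumerate}

Conventions and ingredient (i) occupy \S\ref{prelim}. Ingredients (ii), (iv) and (iii) are the subjects of \S\ref{degen}, \S\ref{micro} and \S\ref{family}, respectively. The results stated above are deduced in \S\ref{automorphy}.

\section{Notation and preliminaries}\label{prelim}

From now on $G$ is non-trivial and $p\nmid\#W$. Thus $p$ is odd and very good for $G$ \cite[Lemma 3.9]{BHKT}, and we identify $\fg=\operatorname{Lie}G$ with its dual by an invariant form. Fix a pinning, with Borel subgroup $B=TN$ and $r$ simple roots, and let $2\check\rho$ be the sum of the positive coroots. We write $E,k,\varpi$ for the fraction field, residue field and a uniformizer of $\cO$, and put $U=X-S$. Fix a non-trivial character $\psi:\bF_q\to\cO^\times$, with Artin--Schreier sheaf $\cL_\psi$. If $n\in N(\bA_K)$ has simple root coordinates $n_i$, put
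\[
\operatorname{res}(n)=\Bigl(\sum_v\tr_{k(v)/\bF_q}\operatorname{Res}_v(n_i\eta)\Bigr)_i\in\bF_q^r,
\qquad \psi_N(n)=\psi\Bigl(\sum_i\operatorname{res}(n)_i\Bigr).
\]
The measure on $N(K)\backslash N(\bA_K)$ has total mass $1$.

\subsection{Traces}

Let $R$ be a power series ring over $\cO$ in finitely many variables, $\gamma$ an $\cO$-algebra automorphism of $R$, and $\theta:R\to\Lambda$ a homomorphism with $\theta\gamma=\theta$. Let $u$ be a $\gamma$-semilinear endomorphism of a finite $R$-module $M$. Lift $u$ to a finite free resolution of $M$. After tensoring with $\Lambda$ the lift becomes linear, and we let $\tr(u\mid M)\in\Lambda$ be its alternating trace. This is independent of choices by homotopy invariance, and additive in short exact sequences by the horseshoe lemma. Consequently, if $u$ acts on a perfect complex $C$, its trace on $C\otimes^L_R\Lambda$ is $\sum(-1)^i\tr(u\mid H^i(C))$.

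\begin{lemma}\label{trace}
The element $\tr(u\mid M)$ depends only on the pair $(M[1/l],u)$. It is a unit if $u$ is bijective and $M[1/l]$ is an invertible $R[1/l]$-module.
\end{lemma}
\begin{proof}
For the first assertion we must show that the trace vanishes when $M$ is killed by a power of $\varpi$. By additivity we may assume $\varpi M=0$. As $R/\varpi$ is regular, $M$ has a finite free resolution over $R/\varpi$, to which $u$ lifts. So we may assume $M=(R/\varpi)^n$. Any lift of $u$ to $R^n$ acts on both terms of the resolution $R^n\xrightarrow{\varpi}R^n$, and the two traces cancel.

In the second case, $M\to M^{\vee\vee}$ is an isomorphism after inverting $l$. Since $R$ is factorial, $M^{\vee\vee}$ is free of rank one, and $u$ multiplies a generator by a unit.
\end{proof}

\subsection{Sheaves}

We use constructible adic complexes with coefficients in $R$; see \cite[\S6]{BS} and, for the perverse $t$-structure, \cite[Appendix A]{GL}. Their stalks are perfect complexes. All sheaf operations are derived. On a stack, boundedness and constructibility are required on each smooth chart of finite type. By $R[1/l]$-sheaves we mean such complexes with $l$ inverted, over each quasi-compact open substack.

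For a closed point $x$ of $\Spec R[1/l]$ with residue field $E_x$, put $\cF_x=\cF\otimes^L_RE_x$. Nakayama's lemma, applied to stalks, shows that a map of $R[1/l]$-sheaves is an isomorphism if it is one at every $x$, and that $\cF\in{}^pD^{\le0}$ if every $\cF_x\in{}^pD^{\le0}$.

\begin{lemma}\label{flat}
Let $\cF$ be a perverse $R[1/l]$-sheaf. Suppose that for every Artinian local quotient $C=R[1/l]/I$, the perverse sheaf $\cF/I\cF$ is flat over $C$. Then $\cF\otimes^LC=\cF/I\cF$ for all such $C$.
\end{lemma}
\begin{proof}
After enlarging $E$, the radical of $I$ is generated by a regular sequence $(y_j)$. Put $I_n=(y_j^n)$ and $C_n=R[1/l]/I_n$. Perverse sheaves are noetherian on each chart, so the proof of \cite[II, Lemme 9]{SGA2} applies: for $i>0$ the system of Koszul homology objects $\pH^{-i}(\cF\otimes^LC_n)$ is pro-zero. Now write $\cF\otimes^LC=(\cF\otimes^LC_n)\otimes^L_{C_n}C$, let $n$ grow, and use the flatness of $\cF/I_n\cF$.
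\end{proof}

\subsection{Hecke and Whittaker functors}\label{functors}

\begin{definition}
A \emph{degeneration} consists of:
\begin{enumerate}
\item a smooth affine curve $\Delta$ with a rational point $0$;
\item a flat projective family $\cY\to\Delta$ of geometrically reduced and connected curves, smooth over $\Delta-0$;
\item a relatively ample line bundle $\vartheta$ with an isomorphism $\vartheta^2\cong\omega:=\omega_{\cY/\Delta}$;
\item an open subset $\cY^\circ\subset\cY$, smooth over $\Delta$, whose complement is a finite subset of the special fibre $Y_0$.
\end{enumerate}
\end{definition}

Fix an algebraic closure $L$ of the function field of $\Delta$, and a valuation of $L$ above $0$. Put $Y=\cY_L$ and $\pi=\pi_1(Y)$. The genus $g$ of $Y$ is at least $2$. The stack $\cB=\Bun_G(\cY/\Delta)$ is smooth over $\Delta$. We write $j$ for the inclusion of the locus over $\Delta-0$, and $\Psi$ for nearby cycles from the fibre over $L$ to the geometric fibre over $0$. With finite coefficients, $\Psi$ is the colimit of the restrictions of $j_*$ to the special fibre, over finite extensions of $\Delta$; one then passes to adic limits (cf. \cite[\S4.1]{GR}).

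Fix a stable $\cO$-lattice in each representation $V$ of $\hG$. The geometric Satake equivalence \cite{MV} gives Hecke functors $\sH_V$, from sheaves on $\cB$ to sheaves on $\cB\times_\Delta\cY^\circ$. We normalize them so that the trivial representation gives pullback. The $n$-fold iterate $\sH_V^{(n)}$ is $S_n$-equivariant. Locally in the smooth topology, a Hecke functor is an external product with a fixed sheaf followed by a proper direct image. Hence it commutes with $j_*$ and $\Psi$. We normalize the half Tate twist so that $\sH_V$ induces the operators $T_{V,v}$ on trace functions.

Let $\cE_0=2\check\rho(\vartheta)$. Its root line bundles of height $i$ are $\omega^i$. On each fibre $H^1(\omega)$ is the ground field, by the residue map, and $H^1(\omega^i)=0$ for $i\ge2$. Thus torsors under $N_{\cE_0}$ over an affine base are classified, up to isomorphism, by their $r$ residues. The corresponding family of $G$-bundles defines $\iota:\bA^r_\Delta\to\cB$. With $\mathrm{pr}:\bA^r_\Delta\to\Delta$ the projection, put
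\[
\Wh_!(\cF)=\mathrm{pr}_!\bigl(\iota^*\cF\otimes\cL_\psi({\textstyle\sum} x_i)\bigr),\qquad
\Wh_*(\cF)=\mathrm{pr}_*\bigl(\iota^!\cF\otimes\cL_\psi({\textstyle\sum} x_i)\bigr).
\]
We use the same notation on the fibres of $\cB$.

\section{Degenerations and deformation rings}\label{degen}

\begin{proposition}\label{curve}
Let $H$ be a non-trivial finite group, $\widetilde U\to U$ an $H$-torsor, and $e\ge1$. There is a degeneration over $\bF_q$, an $H$-torsor $\cT$ on $\cY^\circ$, and an open immersion $U\subset Y_0\cap\cY^\circ$, such that:
\begin{enumerate}
\item $\cT|_U\cong\widetilde U$, and $\vartheta|_U$ has a generator with square $\eta$.
\item $\cT|_Y$ is connected.
\item For every finite abelian group $A$ killed by $e$, the map $H^2(H,A)\to H^2(Y,A)$ is zero.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The ambient variety.} Choose generators $a_1=1,a_2,\dots,a_m$ of the coordinate ring of $\widetilde U$, with $m\ge4$ even. Let $\bP$ be the projective space of $\bF_q[H]^m$, with coordinates $x_{i,h}$. Put $Q=\bP/H$ and $n=\dim Q$. The image $Q^\circ$ of the free locus is smooth, carries an $H$-torsor, and has complement of codimension at least $m$.

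The bundle $\cO_\bP(\#H)$ is geometrically generated by norms of linear forms, so it descends to an ample line bundle $\cM$ on $Q$. As $m$ is even, $H$ acts with determinant $1$, and therefore $\omega_{Q^\circ}\cong\cM^{-m}$. Let $Q_s$ be the affine open subset where the section $s=\prod_hx_{1,h}$ of $\cM$ is non-zero. The equivariant map $u\mapsto(a_i(uh))_{i,h}$ is a closed immersion of $\widetilde U$ into the preimage of $Q_s$. It lands in the free locus, so $U$ becomes a closed subscheme of $Q_s$, contained in $Q^\circ$, on which the torsor is $\widetilde U$.

\emph{The special fibre.} The conormal bundle of $U$ has trivial determinant, since $s$ trivializes $\cM|_U$ and $\eta$ trivializes $\omega_U$. As $U$ is an affine curve, this bundle is free. Choose functions $g_1,\dots,g_{n-1}$ on $Q_s$ which vanish on $U$ and give a basis of it. Multiplying $g_1$ by a lift of a unit on $U$, we arrange that the adjunction isomorphism takes $s^{-m}$ to $\eta$. Let $F\subset Q$ be the complement of the open subset of $Q^\circ\cap Q_s$ where $dg_1\wedge\dots\wedge dg_{n-1}\ne0$. Then $\dim F\le n-1$, and $F$ meets the closure $\overline U$ of $U$ in a finite set.

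We choose successively sections
\[
f_i=s^{d_i}g_i+u_i^p\in H^0(Q,\cM^{d_i})\qquad(1\le i\le n-1),
\]
where $d_i$ is a large multiple of $2pe$ and $u_i$ vanishes on $\overline U$. (The use of $p$-th powers is borrowed from \cite{Po}.) On each positive-dimensional component of $F\cap\{f_1=\dots=f_{i-1}=0\}$, pick a closed point outside $\overline U$. For large $d_i$ the values of $u_i$ at these points are arbitrary, so we can make $f_i$ non-zero at all of them. The common zero scheme of the $f_i$ then meets $F$ in a finite set $F_0$. Since $d(f_i/s^{d_i})=dg_i$, it is a smooth curve outside $F_0$, and contains $U$ as an open subscheme.

\emph{The family.} By Bertini's theorem, for a general tuple of sections of the same degrees, the first $n-2$ cut out a smooth surface in $Q^\circ$ and the last cuts out a smooth curve in that surface. Choose polynomials $f_i(t)$ with $f_i(0)=f_i$ which are general in this sense over $\bF_q(t)$. Let $\Delta\subset\bA^1$ be a small neighbourhood of $0$. Let $\cY^\circ\subset Q^\circ\times\Delta$ be the zero scheme of the $f_i(t)$ with $F_0\times0$ removed, and let $\cY$ be the normalization of its closure in $Q\times\Delta$.

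The preimage of $Y$ in $\bP_L$ is a complete intersection of positive dimension, hence connected. This gives (ii), and Zariski's theorem shows that all geometric fibres of $\cY$ are connected. The normal surface $\cY$ is Cohen--Macaulay, so the generically smooth curve $Y_0$ is geometrically reduced. The reflexive sheaf $\omega_{\cY/\Delta}$ agrees with $\cM^{\sum d_i-m}$ outside a finite set, hence everywhere. We take $\vartheta=\cM^{(\sum d_i-m)/2}$, and (i) follows.

Finally, $Y$ is a divisor of class $d_{n-1}c_1(\cM)$ on a smooth projective surface $\Sigma$ to which the torsor extends. For $c\in H^2(H,A)$ we get $\int_Yc=d_{n-1}\int_\Sigma c\cup c_1(\cM)=0$.
\end{proof}

Let $\hG^{sc}\to\hG$ be the simply connected cover and $e$ its degree, which is prime to $p$. Call $k$ \emph{large} if it has the following two properties.
\begin{itemize}
\item[(a)] For every finite extension $\cO'/\cO$, a subgroup of $\hG(\cO')$ whose reduction contains $\hG(k)$ is Zariski dense.
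\item[(b)] $\hG(k)$ has no non-zero coinvariants on $\operatorname{Lie}\hG^{sc}_k$.
\end{itemize}
Both hold as soon as $k$ contains a suitable finite field. Indeed, in characteristic zero the pairs generating a dense subgroup form a non-empty open subset of $\hG^2$, defined over $\mathbb Q$ \cite[Theorem 4.1]{BGGT}. Take a function in $\mathbb Z[\hG^2]$, not divisible by $l$, which vanishes on the complement. Then (a) holds if this function is non-zero at a point of $\hG(k)^2$. For (b), a linear form invariant under the algebraic group kills the root vectors and their brackets, and these span $\operatorname{Lie}\hG^{sc}_k$.

Suppose that $k$ is large and that $\Lambda$ is local with residue field $k$. Apply Proposition \ref{curve} to $H=\hG(\Lambda)$ and the torsor defined by $\sigma$. We obtain a surjection $\rho_\Lambda:\pi\to\hG(\Lambda)$. Fix $\gamma\in\operatorname{Aut}(L/\bF_q(t))$ which preserves the valuation and lifts geometric Frobenius. If $\gamma$ also acts on $R$, a \emph{$\gamma$-structure} on an $R$-sheaf over $L$ means a semilinear isomorphism with its pullback by $\gamma$.

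\begin{proposition}\label{ring}
There is a power series ring $R$ over $\cO$, with an automorphism $\gamma$, a map $\theta:R\to\Lambda$ satisfying $\theta\gamma=\theta$, and a local system $\rho:\pi\to\hG(R)$ with a $\gamma$-structure, such that:
\begin{enumerate}
\item $\theta$ takes $\rho$, with its $\gamma$-structure, to $\cT|_Y$.
\item For each closed point $x$ of $\Spec R[1/l]$, the image of $\rho_x$ is Zariski dense.
\end{enumerate}
\end{proposition}
\begin{proof}
Lifting $Y$ to characteristic zero presents $\pi$ as a quotient of the completion of a surface group $\Pi$. The specialization map is an isomorphism on maximal prime-to-$p$ quotients, for $Y$ and for each of its finite \'etale covers \cite[X]{SGA1}. So a homomorphism from $\Pi$ to a finite group factors through $\pi$ if it does so modulo a normal subgroup of order prime to $p$. In particular, $\pi$ and $\Pi$ have the same liftings of $\bar\rho:\pi\to\hG(k)$.

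The product of commutators defines $\kappa:\hG^{2g}\to\hG^{sc}$. A lifting over an Artinian ring $A$ satisfies $\kappa=1$ if and only if it lifts to a homomorphism $\pi\to\hG^{sc}(A')$ for some finite free $A$-algebra $A'\neq0$. This condition is invariant under automorphisms of $\pi$ and conjugation. It holds for $\rho_\Lambda$, by Proposition \ref{curve}(iii) applied to the central extension of $H$ inside a suitable $\hG^{sc}(\Lambda')$.

The map $\kappa$ is smooth at $\bar\rho$. To see this, pull it back to $(\hG^{sc})^{2g}$. The cokernel of the differential is then $H^2(\Pi,\operatorname{Lie}\hG^{sc})$, the space of coinvariants, which is zero by (b). The completed local ring $R^\square$ of $\kappa^{-1}(1)$ at $\bar\rho$ is therefore a power series ring. Let $\rho$ be its universal lifting. Property (ii) follows from (a).

Choose a power series ring $R_0$ surjecting onto $\Lambda$. Put $R=R_0\mathbin{\widehat\otimes}R^\square$, and define $\theta$ using $\rho_\Lambda$. Lift $\gamma$ to an element $\tilde\gamma$ of the fundamental group of the generic fibre of $\cY$, and lift the image of $\tilde\gamma$ in $H$ to $h\in\hG(R_0)$. The operation $\rho\mapsto h^{-1}\rho(\tilde\gamma\,\cdot\,\tilde\gamma^{-1})h$ defines an $R_0$-automorphism of $R$ fixing $\theta$, and $h$ supplies the $\gamma$-structure.
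\end{proof}

We will use the following remark. Suppose that the reduction of an adic $\hG$-local system on $Y$ extends to $\cY^\circ$. Then each of its finite quotients extends to $\cY^\circ$ after a finite extension of $\Delta$. This follows from Abhyankar's lemma and purity, since the inertia along $Y_0$ acts through an $l$-group.

\section{A microlocal calculation}\label{micro}

In this section the degeneration is over $\overline\bF_q$.

\begin{theorem}\label{nearby}
Let $\tau:\pi\to\hG(\cO)$ be a local system whose reduction extends to $\cY^\circ$. Let $\cF$ be a perverse $E$-sheaf on $\Bun_G(Y)$ such that $\sH_V\cF\cong\cF\boxtimes V_\tau$ for each irreducible $V$. Then:
\begin{enumerate}
\item The natural map $\Wh_!(\Psi\cF)\to\Wh_!(\cF)$ is an isomorphism.
\item $\Wh_!(\cF)$ and $\Wh_*(\cF)$ have the same total dimension.
\end{enumerate}
\end{theorem}

The proof involves only a fixed quasi-compact open substack of $\cB$, and we tacitly restrict all sheaves to it.

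\subsection{Singular support}

We use singular support in the sense of Beilinson \cite{Be}, on the total space $\cB$. A covector at a bundle $\cE$ on a fibre $Y_\delta$ has a \emph{relative part}, which is a Higgs field $\varphi\in H^0(Y_\delta,\fg_\cE\otimes\omega)$. The next lemma adapts \cite[\S20 and Appendix H]{AG+} to our situation.

\begin{lemma}\label{nilp}
There is a finite set of irreducible representations $V$ with the following property. Let $\cG$ be a constructible $\cO/\varpi^n$-complex of finite Tor-dimension on $\cB$, whose reduction $\overline\cG$ is perverse up to shift. Let $c<n$. Suppose that for each $V$ in the set, multiplication by $\varpi^c$ on $\sH_V\cG$ factors through the external product of $\cG$ with a local system on $\cY^\circ$. Then every covector in $\Ssupp(\overline\cG)$ above $\cE_0$ has nilpotent relative part.
\end{lemma}
\begin{proof}
Suppose that $\xi\in\Ssupp(\overline\cG)$ has a relative part $\varphi$ which is not nilpotent. Since $Y_\delta\cap\cY^\circ$ is dense in $Y_\delta$, it contains a point $x$ where $\varphi(x)$ is not nilpotent. Choose a coordinate $z$ at $x$ and a formal trivialization in which the semisimple part $s\ne0$ of $\varphi(x)$ lies in $\operatorname{Lie}T$.

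\emph{A modification.} In a fixed basis of $X_*(T)$ there is a $\lambda_0$ with $(s,d\lambda_0)\ne0$. Let $W'$ be generated by the reflections in the roots which vanish on $s$. Put $\lambda=\sum_{w\in W'}w\lambda_0$ and $M=Z_G(\lambda)$. Only finitely many $\lambda$ arise in this way. The Lie algebra $\fm$ of $M$ contains the centralizer of $s$, so $\ad\varphi(x)$ is invertible on $\fg/\fm$, and
\[
(\varphi(x),d\lambda)=\#W'\cdot(s,d\lambda_0)\ne0 .
\]
By Hensel's lemma we may change the trivialization so that $\varphi\in\fm[[z]]\,dz$.

Consider the points $a\in\Gr_G$ for which $\Ad(a^{-1})\varphi$ has no pole. They all lie in $\Gr_M$. Indeed, write $a=mu$, with $u$ in the unipotent radical of a parabolic subgroup with Levi factor $M$. Then $\Ad(m^{-1})\varphi$ has no pole and acts on $(\fg/\fm)[[z]]$ with unit determinant. Induction along a central series shows that $u$ has no pole. Among these points, $z^\lambda$ is isolated in the orbit $\Gr_G^\lambda$. For $\lambda$ is central in $M$, so every other point of its component of $\Gr_M$ has a type of strictly greater length.

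\emph{An isolated characteristic point.} Let $\mathrm{Hk}$ be the stack of modifications of type exactly $\lambda$. It has smooth projections $h':\mathrm{Hk}\to\cB$, recording the source, and $h:\mathrm{Hk}\to\cB'=\cB\times_\Delta\cY^\circ$, recording the target and the point. Let $y$ be the modification $z^\lambda$ of $\cE_0$ at $x$. Let $\mathcal C$ be the stack of triples $(y_1,\xi_1,\xi_1')$ with $y_1\in\mathrm{Hk}$, $\xi_1\in\Ssupp(\overline\cG)$, and $h'^*\xi_1=h^*\xi'_1$ at $y_1$.

By Serre duality, such a $\xi_1'$ exists exactly when the relative part of $\xi_1$ acquires no pole under the modification. It is then unique, and the two Higgs fields agree generically. So we have a point $(y,\xi,\xi')\in\mathcal C$. Moving the modification to $(z-\epsilon)^\lambda$ fixes the source and deforms the target by the cocycle $\pm d\lambda/z$. Hence the component of $\xi'$ along the curve is $\pm(\varphi(x),d\lambda)\ne0$.

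Apply the isolation statement to $\lambda$ and to $-\lambda$. It shows that both maps
\[
\mathcal C\to\Ssupp(\overline\cG)\times_\Delta\cY^\circ,\qquad \mathcal C\to T^*\cB'
\]
are quasi-finite near this point. Since $\dim\Ssupp(\overline\cG)=\dim\cB$, we get $\dim\mathcal C\le\dim\cB'$ there.

Pass to a smooth affine chart of $\cB'$, and choose a function $b$ with differential $\xi'$ at $h(y)$. Take a finite-dimensional space of functions which vanish to second order at $h(y)$ and whose differentials span the cotangent space at every other point. Add a general member of it to $b$. By a dimension count, the graph of $db$ now meets the image of a neighbourhood of $(y,\xi,\xi')$ in finitely many points. Therefore $y$ is an isolated characteristic point of $b\circ h$ for $h'^*\overline\cG$.

\emph{The contradiction.} By the Milnor formula and the positivity of characteristic cycles \cite[Theorem 5.9, Proposition 5.14]{Sa}, the vanishing cycles $\phi_{bh}(h'^*\overline\cG)_y$ are non-zero. By perversity they lie in one degree. So $\phi_{bh}(h'^*\cG)_y$ is a shift of a non-zero free $\cO/\varpi^n$-module. Let $V$ be the representation corresponding to the closure of $\mathrm{Hk}$. Proper base change makes this module a direct summand of $\phi_b(\sH_V\cG)_{h(y)}$.

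On the other hand, $db$ has a non-zero component along the curve. So $b$ is locally acyclic for the external product of $\cG$ with any local system, and $\varpi^c$ kills $\phi_b(\sH_V\cG)_{h(y)}$. This contradicts $c<n$.
\end{proof}

\subsection{The Whittaker coefficient}

\begin{lemma}\label{whit}
Let $\cG$ be a constructible $k$-complex on $\cB$, perverse up to shift, such that every covector of $\Ssupp(\cG)$ above $\cE_0$ has nilpotent relative part.
\begin{enumerate}
\item If $\cG=j_*j^*\cG$, then $\Wh_!(\cG)=j_*j^*\Wh_!(\cG)$.
\item The generic stalks of $\Wh_!(\cG)$ and $\Wh_*(\cG)$ are each concentrated in one degree, and have the same dimension.
\end{enumerate}
\end{lemma}
\begin{proof}
We use Verdier specialization \cite{Ve} followed by the Fourier transform; compare \cite{AS}. We work \'etale locally on $\Delta$, and write $\sim$ for isomorphism up to shift.

\emph{Step 1: a chart.} Let $\bV$ be the vector bundle on $\Delta$ with fibres $H^1(\fg_{\cE_0})$. The grading by height gives $\bV=\bigoplus_{i\le1}\bV_i$, with $\bV_1=\bA^r_\Delta$. Its dual $\bV^\vee$ is the space of Higgs fields on $\cE_0$.

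Choose a smooth affine chart $Z_0\to\Bun_T(\cY/\Delta)$ with a section $o$ above $\cE_0$, along which the relative tangent space is $\bV_0$. After shrinking, there is an \'etale map $Z_0\to\bV_0$ with zero locus $o$ and with the identity as derivative there. Choose disjoint sections of $\cY^\circ$ meeting every component of every fibre. Identify the universal $T$-bundle with $\cE_0$ along their formal neighbourhoods, and represent bases of the spaces $H^1(\omega^i)$ by polar parts there. Regluing by the corresponding products of root elements gives
\[
c:Z=Z_0\times_\Delta\bigoplus_{i\ne0}\bV_i\longrightarrow\cB .
\]
This map factors through $[Z/T]$ and restricts to $\iota$ on $\bV_1$. It is smooth along $o$, hence along $\bV_1$ by equivariance. There is also an equivariant \'etale map $z:Z\to\bV$. We write $\cG$ for $c^*\cG$ as well.

\emph{Step 2: specialization.} Put
\[
\cD=\{(y,v,t)\in Z\times_\Delta\bV\times\bA^1: z(y)=t^2v\}.
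\]
Let $j':Z\times\bG_m\to\cD$ be the locus $t\ne0$. Put $\cK=j'_*\cG$, and let $\cN$ be its restriction to the locus $t=0$, which is $\bV$. We claim that
\begin{equation}\label{sp}
\cN|^*_{\bV_1}\sim\iota^*\cG\otimes H^*(\bG_m),\qquad \cN|^!_{\bV_1}\sim\iota^!\cG\otimes H^*(\bG_m).
\end{equation}
The complex $\cK$ is equivariant for the action
\begin{equation}\label{action}
a\cdot(y,v,t)=\bigl(2\check\rho(a)^{-1}y,\ a^2\,2\check\rho(a)^{-1}v,\ a^{-1}t\bigr).
\end{equation}
The fixed locus is $\bV_1$, the attractor is $\bV$, and the repeller is $\bV_1\times\bA^1$. Let $p^\pm$ be the inclusions of the last two in $\cD$, and $q^\pm$ their projections to $\bV_1$. Braden's theorem \cite{Br} gives
\[
q^-_!p^{-*}\cK\cong q^+_*p^{+!}\cK=0,\qquad q^+_!p^{+*}\cK\cong q^-_*p^{-!}\cK .
\]
Over $t\ne0$, equivariance identifies $p^{-*}\cK$ and $p^{-!}\cK$ with the pullbacks of $\iota^*\cG$ and $\iota^!\cG$ to $\bV_1\times\bG_m$. The first identity and excision give the first formula in \eqref{sp}. The second identity gives the other, by base change for $j'_*$ and the contraction principle $q^+_!\cN=\cN|^!_{\bV_1}$.

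\emph{Step 3: Fourier transform.} Let $\widehat\cN$ be the Fourier transform of $\cN$. Let $\mathsf f\in\bV_1^\vee$ be the functional $\sum x_i$, which is a principal nilpotent Higgs field. The fibre of $\bV^\vee\to\bV_1^\vee$ above it is
\[
\Sigma=\mathsf f+H^0(\mathfrak b_{\cE_0}\otimes\omega).
\]
Put $\mu=\widehat\cN|_\Sigma$. The action map $T\times\Sigma\to\bV^\vee$ is \'etale, so the two restrictions of any $T$-equivariant complex to $\Sigma$ agree up to shift. The dual of \eqref{action} contracts $\Sigma$ to $\mathsf f$. The Fourier transform exchanges restriction to a subbundle with direct image along the dual projection. So \eqref{sp} and the contraction principle give, for $\mathrm{pr}:\Sigma\to\Delta$,
\begin{equation}\label{stalks}
\begin{aligned}
\mathsf f^!\mu=\mathrm{pr}_!\mu&\sim\Wh_!(\cG)\otimes H^*(\bG_m),\\
\mathsf f^*\mu=\mathrm{pr}_*\mu&\sim\Wh_*(\cG)\otimes H^*(\bG_m).
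\end{aligned}
\end{equation}

\emph{Step 4: $\widehat\cN$ is supported on nilpotent Higgs fields.} Let $\overline\bV$ be the projective completion of $\bV$. The extension by zero of $\cL_\psi(\langle\varphi,v\rangle)$ to $\overline\bV\times\bV^\vee$ is universally locally acyclic over $\overline\bV$ \cite[2.4.4]{KL}. Tensoring with a locally acyclic complex commutes with direct images on the base \cite[Th.~finitude, Appendice]{SGA45}. Apply this on the closure of $\cD$ in $Z\times\overline\bV\times\bA^1$, which is proper over $Z\times\bA^1$. Proper base change then identifies $\widehat\cN$, up to shift, with the restriction to $o\times\bV^\vee\times0$ of the direct image from $t\ne0$ of
\[
\cG\otimes\cL_\psi(b/t^2),\qquad b(y,\varphi)=\langle\varphi,z(y)\rangle .
\]
At $(o,\varphi)$, the covector $db$ comes from a covector on $Z$ with relative part $\varphi$. If $\varphi$ is not nilpotent, $b$ is therefore universally locally acyclic for $\cG$ near this point. There, the direct image is the tensor product of $\cG$ with the pullback under $b$ of the direct image of $\cL_\psi(w/t^2)$ from $\bA^1\times\bG_m$ to $\bA^2$. The latter vanishes along $t=0$, again by \cite[2.4.4]{KL}.

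In very good characteristic, the orbit map of $\mathsf f$ is an isomorphism from $N$ onto the nilpotent locus of $\mathsf f+\mathfrak b$ \cite[\S3.2]{Ri}. Twist this by $\omega$, and recall that the fibres of $\cY$ are reduced. We find that on each geometric fibre $\mu$ is supported on the single orbit $A\cdot\mathsf f$, where $A=H^0(N_{\cE_0})$.

\emph{Step 5: invariance.} Let $u$ be a section of $A$ over $\Delta$. It defines a section $(o,o,u)$ of $Z\times_\cB Z$. Choose a slice through this section which is \'etale over $Z$ under both projections. The two pullbacks of $\cG$ to the slice agree, and the derivatives of the projections differ by $u$. Now $\cD$ is the deformation of $Z$ to the normal cone of $o$, pulled back by $t\mapsto t^2$. So the formation of $\cN$ commutes with \'etale maps of pointed schemes. It follows that $u^*\cN\cong\cN$, and hence $u^*\mu\cong\mu$. Every point of the special fibre of $A$ extends to a section. The same argument applies over $L$.

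\emph{Step 6: conclusion.} Let $i$ denote the inclusion of the fibre over $0$. In case (i) we have $i^!\Wh_*(\cG)=0$. By \eqref{stalks} and contraction,
\[
(i^!\mu)_{\mathsf f}=\mathrm{pr}_*i^!\mu=i^!\mathrm{pr}_*\mu=0 .
\]
But $i^!\mu$ is invariant under $A$ and supported on $A\cdot\mathsf f$, so $i^!\mu=0$. Hence $i^!\mathsf f^!\mu=0$, and \eqref{stalks} gives $i^!\Wh_!(\cG)=0$. This is (i).

For (ii) we work over $L$. Since $j'$ is affine, $\cK$ is perverse up to shift near $t=0$. So $\cN$, $\widehat\cN$ and $\mu$ lie in two consecutive perverse degrees. By invariance, $\mu$ is locally constant on the smooth orbit which supports it. Thus $\mathsf f^!\mu\sim\mathsf f^*\mu$, and these lie in two consecutive degrees. Now apply \eqref{stalks}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nearby}]
Choose a torsion-free perverse lattice $\cF_\cO$ in $\cF$. There is an integer $c$ such that, for each $V$ in Lemma \ref{nilp}, multiplication by $\varpi^c$ on $\sH_V\cF_\cO$ factors through $\cF_\cO\boxtimes V_\tau$. Fix $n>c$.

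After any sufficiently large finite extension of $\Delta$, and shrinking, these data descend modulo $\varpi^n$ to $\Delta-0$, and $\tau\bmod\varpi^n$ extends to $\cY^\circ$. The functor $j_*$ is $t$-exact and commutes with $\sH_V$. So Lemma \ref{nilp} applies to $j_*(\cF_\cO/\varpi^n)$, and Lemma \ref{whit} applies to $j_*(\cF_\cO/\varpi)$. Taking the colimit over the extensions of $\Delta$ proves (i) for $\cF_\cO/\varpi$, hence for $\cF_\cO$ by Nakayama's lemma. By Lemma \ref{whit}(ii), $\Wh_!(\cF_\cO)$ and $\Wh_*(\cF_\cO)$ are shifts of free modules of the same rank.
\end{proof}

\section{A family of Hecke eigensheaves}\label{family}

\subsection{Summary of the geometric Langlands equivalence}

We work on the smooth curve $Y$ over $L$. Put $\cP=\iota_!\cL_\psi(-\sum x_i)$. Up to shift this is the vacuum Poincar\'e sheaf of \cite{GR}. Given a $\hG$-local system $\rho$ on $Y$, define
\[
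\Av_V(\cF)=\mathrm{pr}_!(\sH_V\cF\otimes V_\rho^\vee)[2](1),\qquad \mathrm{pr}:\Bun_G(Y)\times Y\to\Bun_G(Y).
\]
The group $S_d$ acts on the iterate $\Av_V^d$.

Let $\mathrm{LS}$ be the stack over $\Ql$ of $\hG$-local systems with restricted variation \cite{AG+}, and $\tau$ its universal local system. The component of a local system with Zariski dense image is the product of its smooth deformation space with $BZ_\hG$. Let $\mathrm{Coh}^\circ$ be the category of bounded complexes on the union of these components whose cohomology is coherent of finite length. If $\rho$ has coefficients in an Artinian local $\Ql$-algebra $C$, put
\[
\cA_V=R\Gamma(Y,V_\tau\otimes V_\rho^\vee)[2](1),
\]
a complex on $\Spec C\times\mathrm{LS}$ in degrees $\le0$.

\begin{theorem}\label{glc}
After a shift of $\cP$, there is a functor $\cQ\mapsto\cQ\star\cP$ from $\mathrm{Coh}^\circ$ to constructible complexes on $\Bun_G(Y)$ with the following properties.
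\begin{enumerate}
\item It takes tensor product with $V_\tau$ to $\sH_V$, compatibly with fusion and permutations.
\item If $\cQ$ is a simple skyscraper sheaf, then $\Wh_*(\cQ\star\cP)$ has total dimension $1$ if $Z_\hG$ acts trivially on $\cQ$, and $0$ otherwise.
\item It is $t$-exact for the perverse $t$-structure.
\item Let $V$ be irreducible with finite kernel, let $d>(2g-2)(\dim V)^2$, and let $\rho:\pi\to\hG(C)$ have Zariski dense reduction. Then $\Sym_C^d\cA_V\in\mathrm{Coh}^\circ$, and $(\Av_V^d\cP)^{S_d}\cong(\Sym^d_C\cA_V)\star\cP$.
\end{enumerate}
\end{theorem}
\begin{proof}
We explain how to extract this from the literature. The hypotheses on $p$ in \cite{AG+,GR,OA1} hold when $p\nmid\#W$. They are standard in very good characteristic, except for the non-degeneracy of the invariant form on centres of Levi subalgebras, which follows by averaging over Weyl groups.

Let $\mathsf P$ be the projector onto sheaves with nilpotent singular support. It commutes with Hecke functors. Define $\cQ\star\cP$ by letting $\cQ$ act on $\mathsf P(\cP)$ through the spectral action \cite[Theorem 14.3.2]{AG+}. This gives (i). By \cite[\S\S1.1--1.3]{GR} the result is constructible, the functor is left adjoint to the Langlands functor on these components, and the Langlands functor takes $\Wh_*$ to global sections. By \cite[Theorem 1.3.9]{GR} and the full support theorem of \cite{OA1}, the Langlands functor is an equivalence. (That theorem allows any algebraically closed ground field when $p\nmid\#W$.) This gives (ii).

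For the rest, lift $Y$ to characteristic zero. The specialization functor of \cite[Theorem 3.1.6, \S4]{GR} is given by nearby cycles, so it is $t$-exact. It preserves $\cP$ and commutes with Hecke functors. Over the components of $\mathrm{LS}$ coming from $Y$, it preserves nilpotent singular support and commutes with the spectral action. In characteristic zero the equivalence is $t$-exact on our components, up to a uniform shift \cite[\S1.6]{FR}. This gives (iii).

Let $\rho_0$ be the reduction of $\rho$. At a point $\tau$ with $V_\tau\not\cong V_{\rho_0}$, the fibre of $\cA_V$ lies in degree $-1$ and has dimension $(2g-2)(\dim V)^2$. So the fibre of $\Sym^d\cA_V$ vanishes. The remaining $\tau$ have dense image, and differ from $\rho_0$ modulo the centre by an automorphism. They are finite in number, in either characteristic, and they all come from $Y$ because $p\nmid\#Z_\hG$.

Now (iv) is formal once we know that $(\Av^d_V\cP)^{S_d}$ has nilpotent singular support, since it then equals its image under $\mathsf P$. By d\'evissage we may take $C=\Ql$. By specialization and the Riemann--Hilbert correspondence, we may work with $D$-modules over $\mathbb C$. There the spectral action is defined on all $D$-modules \cite[\S1.2]{GR1}. The support calculation shows that our object is an iterated extension of summands of Hecke eigensheaves, and these have nilpotent singular support \cite[\S14.4]{AG+}.
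\end{proof}

\subsection{Construction of the family}

Let $R$, $\gamma$ and $\rho$ be as in Proposition \ref{ring}.

\begin{proposition}\label{eigen}
There is a perverse $R$-sheaf $\cF$ on $\Bun_G(Y)$ with a $\gamma$-structure, such that:
\begin{enumerate}
\item For each irreducible $V$ and $n\ge1$ there is an isomorphism of $R[1/l]$-sheaves $\sH_V^{(n)}\cF\cong\cF\boxtimes V_\rho^{\boxtimes n}$, equivariant for $\gamma$ and $S_n$.
\item For each closed point $x$ of $\Spec R[1/l]$, the complex $\cF_x$ is perverse and $\Wh_*(\cF_x)$ has total dimension $1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $C$ range over the Artinian local quotients of $R[1/l]$, with scalars extended to $\Ql$. Each defines a graph
\[
\Spec C\times BZ_\hG\subset\Spec C\times\mathrm{LS}.
\]
Call a perverse $R$-sheaf $\cG$ \emph{good} if, for every $C$, we have $\cG\otimes^LC\cong\cQ\star\cP$ with $\cQ$ a vector bundle on the graph. Theorem \ref{glc}(iii) and Lemma \ref{flat} give the following criterion.
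\begin{itemize}
\item[($*$)] Suppose that for every $C$ we have $\cK\otimes^LC\cong\cQ\star\cP$, where $\cQ$ lies in degrees $\le0$ and $H^0(\cQ)$ is a vector bundle on the graph. Then $\cK[1/l]\in{}^pD^{\le0}$, and $\pH^0(\cK)$ is good, with vector bundle $H^0(\cQ)$.
\end{itemize}

\emph{A first good sheaf.} For irreducible $V$, the sheaf $H^0(\cA_V)$ is the sheaf of coinvariants $(V_\tau\otimes V_\rho^\vee)_\pi$. By Schur's lemma it is a line bundle on the closed substack where $V_\tau\cong V_\rho$. On the graph it is the line bundle given by the central character of $V$. If $V$ has finite kernel, this substack coincides with the graph near $\rho_x$. Indeed, $\operatorname{Lie}\hG$ is a summand of $\operatorname{End}V$, so the map of deformation spaces induced by $V$ is a closed immersion.

Fix $V$ and $d$ as in Theorem \ref{glc}(iv), and irreducible $V_1,\dots,V_m$ generating the representation ring of $\hG$. A local system $\tau$ with $V_{i,\tau}\cong V_{i,\rho_x}$ for all $i$ is conjugate to $\rho_x$, by the argument of \cite[Proposition 6.4]{BHKT}. Hence ($*$) applies to the $S_d$-invariant summand of
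\[
\cK=\Av_{V_1}\cdots\Av_{V_m}\Av_V^d(\cP)
\]
after inverting $l$. Let $\cF_0$ be the image of $\sum_{w\in S_d}w$ acting on $\pH^0(\cK)$. This is a good $R$-sheaf with a $\gamma$-structure, and its vector bundles have rank one.

\emph{Hecke functors on good sheaves.} For irreducible $V$ put $\Phi_V=\pH^0\circ\Av_V$. If $\cG$ is good then so is $\Phi_V\cG$, by ($*$), and its vector bundle is twisted by the central character of $V$. For the rest of the proof we invert $l$. Adjunction and truncation give a natural map
\begin{equation}\label{adj}
\sH_V^{(n)}\cG\longrightarrow\Av_V^n(\cG)\boxtimes V_\rho^{\boxtimes n}\longrightarrow\Phi_V^n(\cG)\boxtimes V_\rho^{\boxtimes n}.
\end{equation}
It is an isomorphism at every $x$, by Theorem \ref{glc}(i), so it is an isomorphism. It is $S_n$-equivariant. Moreover $S_n$ acts trivially on $\Phi_V^n\cG$: at each $x$ it permutes the factors of a tensor power of a line in degree zero, so the complement of the invariants vanishes at each $x$.

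Let $V''$ be an irreducible summand of $V\otimes V'$. Apply \eqref{adj} for $V'$ and then $V$, restrict to the diagonal, and project to $V''$. We get a map $\sH_{V''}\cG\to\Phi_V\Phi_{V'}(\cG)\boxtimes V''_\rho$, hence by adjunction a natural map
\begin{equation}\label{mult}
\Phi_{V''}\cG\longrightarrow\Phi_V\Phi_{V'}\cG .
\end{equation}
This is an isomorphism, as one checks at each $x$. Both \eqref{adj} and \eqref{mult} respect $\gamma$-structures.

The trivial representation gives the identity functor, so $\Phi_V\Phi_{V^\vee}\cong\mathrm{id}$ on good sheaves. An irreducible $V''$ with trivial central character occurs in some $V\otimes V^\vee$, so $\Phi_{V''}\cong\mathrm{id}$. If $V$ and $V'$ have the same central character, it follows that
\[
\Phi_{V'}\cong\Phi_{V'}\Phi_{V^\vee}\Phi_V\cong\Phi_V .
\]
For each character $\zeta$ of $Z_\hG$ choose an irreducible $V_\zeta$ with that central character, and put $\cF=\bigoplus_\zeta\Phi_{V_\zeta}\cF_0$. Then $\Phi_V\cF\cong\cF$ equivariantly for every $V$, and \eqref{adj} gives (i). The fibre $\cF_x$ corresponds to the regular representation of $Z_\hG$, so Theorem \ref{glc} gives (ii).
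\end{proof}

\section{Automorphy}\label{automorphy}

\begin{proof}[Proof of Theorem \ref{main}]
We may replace $\cO$ by a finite unramified extension $\cO'$ and $\Lambda$ by $\Lambda\otimes_\cO\cO'$, because an $\cO$-linear retraction $\cO'\to\cO$ takes a solution over the larger ring to a solution over $\Lambda$. Treating local factors separately, we may thus assume that $\Lambda$ is local with residue field $k$ and that $k$ is large. Take the degeneration, the ring $R$ and the sheaf $\cF$ of Propositions \ref{curve}, \ref{ring} and \ref{eigen}. Define
\[
f_0:\Bun_G(Y_0)(\bF_q)\to\Lambda,\qquad f_0(b)=\tr\bigl(\gamma\mid(\Psi\cF)_b\otimes^L_R\Lambda\bigr).
\]
This is the trace function of the Weil complex $\Psi\cF\otimes^L_R\Lambda$. That complex is constructible of finite Tor-dimension, so the Grothendieck--Lefschetz formula applies to it (see \cite[Theorem 2.3.2]{Va}).

\emph{Hecke eigenvalues.} Apply $\Psi$ to Proposition \ref{eigen}(i), using the remark at the end of \S\ref{degen}. On $\Bun_G(Y_0)\times U^n$ we get an equivariant isomorphism
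\[
\sH_V^{(n)}(\Psi\cF)[1/l]\cong\bigl(\Psi\cF\boxtimes(\Psi V_\rho)^{\boxtimes n}\bigr)[1/l].
\]
Here $\Psi V_\rho$ is a local system on $U$, and $\theta$ takes it to $V_\sigma$. Let $v\in U$ have degree $n$, and list the geometric points above it as $(x_1,\dots,x_n)$. The point $(b,x_1,\dots,x_n)$ is fixed by the composite of $\gamma$ with an $n$-cycle. The trace in $\Lambda$ of this composite is $(T_{V,v}f_0)(b)$ on the left, and $\chi_V(\sigma(\Frob_v))f_0(b)$ on the right. By Lemma \ref{trace} the two traces are equal.

\emph{The Whittaker coefficient.} Theorem \ref{nearby} applies to every $\cF_x$, with $E$ replaced by $E_x$. Hence $\Wh_!(\Psi\cF)$ is a perfect $R$-complex whose fibre at each $x$ has total dimension $1$. After inverting $l$, it is therefore a shift of an invertible module. By Lemma \ref{trace},
\begin{equation}\label{unit}
\sum_{a\in\bF_q^r}f_0(\iota(a))\,\psi\Bigl(\sum_ia_i\Bigr)\in\Lambda^\times .
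\end{equation}

\emph{Passage to ad\`eles.} Let $\nu:X\to Y_0$ be the normalization of the closure of $U$. For a large divisor $D$ with support $S$, the sheaf $\nu_*\cO_X(-D)$ is an ideal of $\cO_{Y_0}$. If $Y'$ is the closed subscheme it defines, then $Y_0$ is the pushout of $X$ and $Y'$ along $D$, and bundles glue accordingly \cite{Fe}. Trivialize $\cE_0$ on $D$. Gluing a bundle on $X$ with level $D$ structure to $\cE_0|_{Y'}$ gives a map
\[
\cE:G(K)\backslash G(\bA_K)/K(D)\longrightarrow\Bun_G(Y_0)(\bF_q),
\]
where $K(D)$ is the principal congruence subgroup. This map respects Hecke correspondences at the places of $U$.

The generator of $\vartheta|_U$ in Proposition \ref{curve}(i) gives $g_0\in\prod_{v\in S}T(K_v)$ with $\cE(g_0)=\cE_0$. If $n\in N(\bA_K)$ is trivial at $S$, then $\cE(ng_0)$ is obtained by regluing $\cE_0$ at points of $U$. The square of the generator is $\eta$, so
\[
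\cE(ng_0)\cong\iota(\operatorname{res}(n)).
\]
Such $n$ are dense in $N(K)\backslash N(\bA_K)$, so this holds for all $n$. Put $f(g)=f_0(\cE(gg_0))$. It has property (i). Since $\operatorname{res}$ is a surjective homomorphism, $\cW(f)$ is $q^{-r}$ times the unit \eqref{unit}. Dividing $f$ by $\cW(f)$ gives (ii).
\end{proof}

\subsection{Comparison with characteristic zero}

Fix a level which is hyperspecial outside $S$. Up to twisting through the degree map, only finitely many pairs $(M,\Pi)$ contribute to that level, where $M$ is a standard Levi subgroup and $\Pi$ is a cuspidal representation of $M(\bA_K)$. We may take $\Pi$ to have central character of finite order. For a large enough $\cO'$, the Hecke eigenvalues of the twists of $\Pi$ define
\[
e_{M,\Pi}:\cH\to\cO'[Z_\hM^\circ].
\]
We use three facts; see \cite[\S8.3]{BHKT}, in particular Lemma 8.15 and its proof, and \cite{VL}.
\begin{itemize}
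\item The target of $e_{M,\Pi}$ is finite over the Hecke algebra of any one place outside $S$.
\item If $e_{M,\Pi}(t)=0$ whenever $M\ne G$, then $t$ kills the compactly supported functions orthogonal to the cusp forms.
\item At each $\overline{\mathbb Z}_l$-point of $Z_\hM^\circ$, the map $e_{M,\Pi}$ specializes to $e_\tau$ for a completely reducible $\tau:\Gamma_{K,S}\to\hM(\Ql)$.
\end{itemize}
Note also that $\phi\mapsto\cW(t\phi)$ is an $\cO$-linear combination of finitely many values of $\phi$. If it vanishes on compactly supported $\Ql$-valued functions, it vanishes on all functions with any coefficients.

\begin{proof}[Proof of Corollary \ref{interp}]
Work at the level of the form $f$ in Theorem \ref{main}. Let $\mathbb T$ be the image of $\cH$ in $A=\prod_{(M,\Pi)}\cO'[Z_\hM^\circ]$. If $t$ maps to zero in $A$, it kills all compactly supported functions, so $e_\sigma(t)=\cW(tf)=0$. Thus $e_\sigma$ factors through $\mathbb T$. Let $I\subset\mathbb T$ be its kernel.

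The ring $\mathbb T$ is noetherian and $A$ is finite over it. By the Artin--Rees lemma, $I^bA\cap\mathbb T\subset I$ for some $b$. The ring $A/I^bA$ is finite, so its units are killed by some integer $n$. It is therefore a quotient of $\prod\cO'[Z_\hM^\circ[n]]$, which is reduced and finite flat over $\cO$. The geometric points of its generic fibre give the $\tau_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{charzero}]
We may enlarge $\cO$ and assume that $\sigma$ takes values in $\hG(\cO)$ \cite[Theorem 4.8]{BHKT}. Let $\fm$ be the kernel of $e_\sigma\bmod\varpi$. We first find $t\in\cH$ with $e_\sigma(t)\ne0$, such that $e_\tau(t)=0$ for every completely reducible $\tau$ with $e_\tau$ congruent, but not equal, to $e_\sigma$.

In a faithful representation of $\hG$, such a $\tau$ has the same Swan conductors as $\sigma$. It is irreducible in some standard Levi subgroup $\hM$. By L.~Lafforgue's theorem \cite{LL} (see \cite{EK}), its restriction to the geometric fundamental group has finitely many possible linear isomorphism classes. Since homomorphisms from a reductive group are rigid, there are finitely many possible $\hM$-conjugacy classes.

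For a fixed restriction, the image of a Frobenius lift lies in a coset of the centralizer $C$ of that restriction in $\hM$. By irreducibility, its orbit under $C$-conjugation and translation by $Z_\hM^\circ$ is open in this coset. There are finitely many open orbits. So the $e_\tau$ lie in a finite union of points and of closed images of tori $Z_\hM^\circ$ with $\hM\ne\hG$. The point $e_\sigma$ lies in none of the latter, because $\Ad\sigma$ has no trivial constituent. After enlarging $\cO$, this gives $t$.

Choose $n$ with $e_\sigma(t)\notin\varpi^n\cO$. Apply Theorem \ref{main} to $\sigma\bmod\varpi^n$, and work at the level of the resulting form $f_n$. Choose $u\notin\fm$ killed by each $e_{M,\Pi}$ whose kernel is not contained in $\fm$. For each remaining pair, the points congruent to $e_\sigma$ are Zariski dense in $Z_\hM^\circ$. Thus $e_{M,\Pi}(tu)=0$ unless $M=G$ and $e_{G,\Pi}=e_\sigma$.

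It follows that $tu$ maps all compactly supported functions into the space of cusp forms with eigenvalues $e_\sigma$. If $\cW$ vanished on that space, we would have $e_\sigma(tu)=\cW(tuf_n)=0$ in $\cO/\varpi^n$, contrary to the choice of $n$ and $u$.
\end{proof}

\end{document}
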